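# The sets of convergence of power series and Fourier series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which subsets of the circle are the exact set of divergence of a power series, of a trigonometric series, of the Fourier series of a function in $L^p$ or $H^p$ ($1\le p\le\infty$), and of the Taylor series of a function in the disc algebra. Power series, trigonometric series and $L^1$ give the same class, which is described by a Dini condition. For $1<p\le\infty$ the class consists of all $G_{\delta\sigma}$ null sets. Continuous functions give a strictly smaller class: their divergence set is never a dense $G_\delta$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. We write $|x-t|$ for distance in $\mathbb T$ and $|E|$ for Lebesgue measure. For a trigonometric series $T=\sum c_ke(kx)$ put
$$S_nT(x)=\sum_{|k|\le n}c_ke(kx),\qquad D(T)=\{x: S_nT(x)\text{ has no finite limit}\}.$$
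The set $D(T)$ is always a $G_{\delta\sigma}$. We call $T$ a power series if $c_k=0$ for $k<0$, and we identify functions with their Fourier series.

Müller [Mü] asked to what extent the Fourier series of a continuous function can diverge. He showed that its partial sums can be universal on any prescribed countable set. Papachristodoulos and Papadimitrakis [PP] then asked how much convergence can be kept outside that set. Behind both questions lies a classical problem: *which sets are exactly of the form $D(T)$?*

### Previous results

For power series, Mazurkiewicz [Ma] showed that every closed set is a set of convergence. Herzog and Piranian [HP] extended this to every $F_\sigma$ set, and Zeller [Ze] proved the same for Fourier series of integrable functions. In the other direction, some $G_\delta$ sets are not sets of convergence (Körner [Kö]; see also Lukashenko [L1]).

For $f\in L^p$, $p>1$, the set $D(f)$ is null by the Carleson–Hunt theorem [C, H]. Kahane and Katznelson [KK] showed that every null set is *contained* in $D(f)$ for some continuous $f$. Equality was obtained for special classes, including $F_\sigma$ sets of logarithmic measure zero [EHP] and closed null sets [B1]; see also [B2]. Lukashenko [L2] found a continuous $f$ for which $D(f)$ is neither $F_\sigma$ nor $G_\delta$.

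Complete characterizations are known for differentiability [Za], for radial limits [Ko], and for localized operators that are uniformly bounded on $L^\infty$ [Ka]. The corresponding problem for trigonometric series and for Fourier series in $L^p$ or $C(\mathbb T)$ is the first open problem listed by Karagulyan [Ka], who refers to Ul'yanov's surveys for it.

### New results

For measurable $E\subset\mathbb T$ put
$$\Pi_E(x)=\int_E\frac{dt}{|x-t|}\in[0,\infty].$$

**Theorem 1.** *For $D\subset\mathbb T$ the following are equivalent.*

- (a) *$D$ is the divergence set of a trigonometric series.*
- (b) *$D$ is the divergence set of a power series.*
- (c) *$D=D(f)$ for a real $f\in L^1$.*
- (d) *$D=D(f)=D(\operatorname{Re}f)$ for some $f\in H^1$.*
- (e) *$D$ is a $G_{\delta\sigma}$, and there are open sets $\Omega_1\supset\Omega_2\supset\cdots$ with $\bigcap_m\Omega_m\subset D$ and*
$$\Pi_{\Omega_m}(x)=\infty\quad\text{for every }m\text{ and almost every }x\in D.$$

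Here is a concrete case. Start from $[0,\frac12]$. At step $n$, remove from each remaining interval its open middle part of relative length $\alpha_n\in(0,1)$, where $\sum\alpha_n<\infty$. Let $K$ be the resulting Cantor set, and let $E$ be a null $G_\delta$ subset of $K$ that is dense in $K$.

**Corollary.** *$E$ is the set of convergence of a power series if and only if $\sum n\alpha_n=\infty$.*

Any two of these Cantor sets correspond under a homeomorphism of $\mathbb T$ that preserves null sets in both directions. Hence sets of convergence cannot be characterized by topology and null sets alone.

**Theorem 2.** (i) *For every null $G_{\delta\sigma}$ set $D$ there is $f\in H^\infty$, with uniformly bounded partial sums, such that $D(f)=D(\operatorname{Re}f)=D$.*

(ii) *For every null $G_\delta$ set $G$ there is $f\in\bigcap_{p<\infty}H^p$ whose series converges off $G$ and satisfies $\operatorname{Re}S_nf\to+\infty$ on $G$.*

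Thus, for $1<p\le\infty$, the divergence sets for $L^p$ and $H^p$ are exactly the null $G_{\delta\sigma}$ sets. For $1<p<\infty$, the sets of unbounded divergence are exactly the null $G_\delta$ sets.

Let $M$ be the uncentred Hardy–Littlewood maximal operator.

**Theorem 3.** *A set $D$ equals $D(f)$ for some $f$ in the disc algebra if and only if it is null and is a countable union of sets $\limsup_jF_j$, where each $F_j$ is a finite union of nondegenerate closed arcs and*
$$\text{for every }y\notin D,\qquad M1_{F_j}(y)\le2^{-j}\quad\text{for all large }j.$$
*One can then also arrange $D(\operatorname{Re}f)=D$. The condition holds for every $G_{\delta\sigma}$ set contained in a null $F_\sigma$ set.*

**Theorem 4.** *If $f\in C(\mathbb T)$ and $D(f)$ is of second category, then $D(f)$ is not a $G_\delta$, and it contains points at which the partial sums are bounded.*

For example, the Liouville numbers are the divergence set of a bounded function but of no continuous function. Theorem 4 applies to every continuous function that is universal, in Müller's sense, on a countable dense set, because its partial sums are unbounded on a dense $G_\delta$.

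For $C(\mathbb T)$ itself, Theorems 3 and 4 give a sufficient condition and an obstruction. We do not obtain a full characterization in that case.

The proofs use two deep results: the Carleson–Hunt maximal inequality in $L^2$, and Kolmogorov's integrable function whose partial sums are unbounded at every point [Zy, Ch. VIII].

## 2. Preliminaries

Constants $c,C>0$ are absolute unless stated otherwise. We write $B(x,r)=\{t:|x-t|<r\}$, and $\lambda I$ denotes the concentric dilate of an arc $I$. For finite intervals $J\subset\mathbb Z$ put
$$S_JT(x)=\sum_{k\in J}c_ke(kx),\qquad S^*T=\sup_J|S_JT|.$$
The Carleson–Hunt inequality, applied to the analytic and antianalytic parts of $f$, gives
$$\|S^*f\|_2\le C\|f\|_2.\tag{1}$$
Since $S^*f\le\|f\|_A:=\sum|\hat f(k)|$, the function $S^*f$ is continuous when $f$ is smooth. In that case also $|f|\le S^*f$ and $|\tilde f|\le2S^*f$, where
$$\tilde f(x)=\mathrm{p.v.}\int f(t)\cot\pi(x-t)\,dt.$$

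For $J=\{a,\dots,b-1\}$, the convolution kernel of $S_J$ is $(e(au)-e(bu))/(1-e(u))$. Hence
$$S^*f(x)\le\int\frac{|f(t)|}{|x-t|}\,dt,\qquad |S_J(hf)-hS_Jf|\le\operatorname{Lip}(h)\|f\|_1.\tag{2}$$
For $x\notin\operatorname{supp}f$ set
$$R_af(x)=\int\frac{f(t)e(-at)}{1-e(x-t)}\,dt.$$
Then $S_Jf(x)=e(ax)R_af(x)-e(bx)R_bf(x)$, and $R_bf(x)\to0$ as $b\to\infty$. Therefore
$$\sup_a|R_af(x)|\le S^*f(x)\le2\sup_a|R_af(x)|.\tag{3}$$
If $f=0$ on $3I$ and $x,y\in\bar I$, the kernels at $x$ and $y$ differ by at most $C|I|/|y-t|^2$ off $3I$. Thus
$$|R_af(x)-R_af(y)|\le CMf(y).\tag{4}$$

We use summation by parts in the form
$$\Big|\sum_{k\in J}m(k)\alpha_k\Big|\le\big(\max_J|m|+\operatorname{Var}_Jm\big)\max_{J'\subset J}\Big|\sum_{k\in J'}\alpha_k\Big|,$$
where $J'$ runs over subintervals.

The *Whitney arcs* of a nonempty closed set $K$ are the maximal half-open dyadic arcs $I$ with $\operatorname{dist}(I,K)\ge2|I|$. They partition $\mathbb T\setminus K$ and satisfy $\operatorname{dist}(I,K)\le5|I|$ and $|I|\le\frac14$. The arcs $3I$ have bounded overlap and are locally finite in $\mathbb T\setminus K$.

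**Lemma 1.** *Let $P_n$ be smooth functions with $\sum\|P_n\|_1<\infty$, and let $E=\{x:S^*P_n(x)\not\to0\}$. Suppose $\sum|P_n(x)|<\infty$ for every $x\notin E$. Then $D(f)=D(\operatorname{Re}f)=E$ for some $f\in H^1$. If $\sum|P_n|$ converges uniformly, $f$ can be taken in the disc algebra.*

*Proof.* Choose trigonometric polynomials $p_n$ with $\|P_n-p_n\|_A\le2^{-n}$. Put
$$f(x)=\sum_np_n(x)\big(e(N_nx)+e(2N_nx)+ie(3N_nx)\big),$$
where $N_n$ grows so fast that all the shifted copies occupy successive disjoint intervals of positive frequencies. Then $f$ belongs to the required space, and its series converges off $E$.

The three shifted copies of a sum $S_Jp_n(x)$ are differences of partial sums of $f$. They are numbers $z_1,z_2,z_3$ of equal modulus with $z_1z_3=iz_2^2$. If they are nonzero, they cannot all make an angle less than $\pi/8$ with the imaginary axis. So one of them has real part of modulus at least $\sin(\pi/8)|S_Jp_n(x)|$. Hence the series of $\operatorname{Re}f$ diverges on $E$. ∎

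## 3. Peak functions with bounded partial sums

The next lemma is a smooth variant of a consequence of Kislyakov's correction theorem [Ki], which rests on work of Vinogradov [V]. We give a direct proof.

**Lemma 2.** *For every nonempty open $W\subset\mathbb T$ there is $g\in C_c^\infty(W)$ with $0\le g\le1$, $\int g\ge|W|/2$ and $S^*g\le C_0$ everywhere. The constant $C_0$ is absolute.*

*Proof.* Let $\mathcal G$ be the convex set of $g\in C_c^\infty(W)$ with $0\le g\le1$ and $\int g\ge|W|/2$. We first show that for each probability measure $\mu$, some $g\in\mathcal G$ satisfies
$$\int S^*g\,d\mu\le C'.\tag{5}$$

Put $\lambda=12/|W|$, and let $Q$ run over the maximal dyadic arcs with $\mu(Q)>\lambda|Q|$. Then $\mu(Q)\le2\lambda|Q|$ and $|\bigcup3Q|\le|W|/4$. Off $\bigcup Q$, the measure $\mu$ has a density at most $\lambda$. Let $\rho$ equal this density off $\bigcup Q$ and equal $\mu(Q)/|Q|$ on each $Q$. Then $\|\rho\|_2^2\le2\lambda$.

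Let $f$ be the indicator of a compact subset of $W\setminus\bigcup3Q$ of measure at least $|W|/2$. By (3) and (4),
$$\sup_QS^*f\le\inf_Q(2S^*f+CMf).$$
Consequently (1) and the maximal theorem give
$$\int S^*f\,d\mu\le C\int(S^*f+Mf)\rho\le C|W|^{1/2}\lambda^{1/2}\le C.$$
Take $g=f*\varphi_r$, where $\varphi_r$ is a standard nonnegative mollifier and $r$ is small. Then $g\in\mathcal G$. The multiplier $\hat\varphi(rk)$ has variation bounded independently of $r$, so $S^*g\le CS^*f$. This proves (5).

The set of real continuous functions that majorize $S^*g$ for some $g\in\mathcal G$ is convex. Suppose it misses the open convex set $\{u:\max u<C'+1\}$. The Hahn–Banach theorem then gives a probability measure $\mu$ with $\int S^*g\,d\mu\ge C'+1$ for all $g\in\mathcal G$, contradicting (5). ∎

**Lemma 3.** *There is $\delta_0>0$ with the following property. If $F$ is compact and $|F|<\delta\le\delta_0$, there is a smooth $g$, supported within distance $C\delta$ of $F$, such that*
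$$0\le g\le1,\qquad\int g\le C\delta,\qquad S^*g\le C_0,$$
*and such that $g=0$ and $\tilde g\ge c$ on $F$.*

*Proof.* Assume $F\ne\emptyset$. Cover $F$ by finitely many disjoint nondegenerate closed arcs $I_j$, each meeting $F$, of total length less than $\delta$. Let $x_j$ be their centres. For a large absolute constant $\kappa$, put
$$Z=\bigcup\kappa I_j,\qquad\delta_0=\frac1{100\kappa},\qquad\lambda=\frac1{100\kappa\delta}\ge1.$$
Let $\mathcal G$ be the convex set of smooth $g$ that satisfy $0\le g\le1$, $\int g\le1/\lambda$ and $S^*g\le C_0$, and that vanish on $Z$ and outside $\bigcup B(x_j,1/\lambda)$.

For a probability vector $(\nu_j)$, the function $h(t)=\sum\nu_j\cot\pi(x_j-t)$ has the same distribution as $\cot\pi t$. This is Boole's lemma. To see it, write
$$\sum_j\nu_j\frac{e(x_j)+z}{e(x_j)-z}=\frac{1+b(z)}{1-b(z)}.$$
The left side equals $-ih(t)$ at $z=e(t)$. The function $b$ is a finite Blaschke product with $b(0)=0$, so it preserves Lebesgue measure on the circle.

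It follows that $|\{\lambda<h<2\lambda\}|=\frac1\pi\int_\lambda^{2\lambda}\frac{ds}{1+s^2}$. Since $|Z|\le1/(100\lambda)$, the open set $W=\{\lambda<h<2\lambda\}\setminus Z$ satisfies
$$\frac1{20\lambda}\le|W|\le\frac1\lambda,\qquad W\subset\bigcup B(x_j,1/\lambda).$$
Lemma 2 gives $g\in\mathcal G$ with $\sum\nu_j\tilde g(x_j)=\int gh\ge1/40$.

As $(\nu_j)$ was arbitrary, separation of convex sets in finite dimensions gives one $g\in\mathcal G$ with $\tilde g(x_j)>1/50$ for every $j$. Since $g$ vanishes on $\kappa I_j$, we have $|\tilde g(x)-\tilde g(x_j)|\le C/\kappa$ on $I_j$. Choose $\kappa$ so that this is at most $1/100$. ∎

Averaging over nested sets, in the spirit of [Za], now gives pointwise control of the partial sums.

**Lemma 4.** *For $0<\varepsilon<1$ there is $\Lambda=\Lambda(\varepsilon)\ge1$ with the following property. If $F$ is compact and $|F|<\delta\le1/\Lambda$, there are a real smooth $g$, supported within distance $\Lambda\delta$ of $F$, and a continuous $w:\mathbb T\to[0,1]$, such that $w\ge c$ on $F$ and, everywhere,*
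$$|g|\le\varepsilon,\qquad|\tilde g-w|\le\varepsilon,\qquad w/2\le S^*g\le Cw+\varepsilon.$$

*Proof.* Fix a large integer $L$. Put $F_1=F$ and $\delta_1=\delta$. Given $F_l$ with $|F_l|<\delta_l$, take $g_l$ from Lemma 3 and set
$$F_{l+1}=F_l\cup\{S^*g_l\ge1/L\}.$$
This set is compact. By (1), its measure is less than $\delta_{l+1}:=CL^2\delta_l$. By (2), it lies within distance $CL\delta_l$ of $F_l$. If $\Lambda$ is large in terms of $L$, we can perform $L$ steps, and all supports stay within distance $\Lambda\delta$ of $F$.

Suppose $x$ belongs to exactly $k$ of the sets $F_1\subset\dots\subset F_L$. For $l>L-k$ we have $g_l(x)=0$ and $\tilde g_l(x)\ge c$. For $l<L-k$ we have $S^*g_l(x)<1/L$. At most one index remains. Therefore
$$\sum_l|g_l(x)|\le2,\qquad\sum_l\tilde g_l(x)\ge ck-C,\qquad\sum_lS^*g_l(x)\le Ck+C.$$
Put $g=(2C_0L)^{-1}\sum g_l$ and $w=\max(\tilde g,0)$. Then $w\le2S^*g\le1$, and $w\ge c$ on $F$. Moreover $|g|\le C/L$, $\tilde g\ge-C/L$ and $S^*g\le Cw+C/L$. Take $L\ge C/\varepsilon$. ∎

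**Lemma 5.** *Given $h\in C(\mathbb T)$, $N\ge0$ and $\eta>0$, there is $\delta>0$ with the following property. For every compact $F$ with $|F|<\delta$, there are a continuous $w:\mathbb T\to[0,1]$ and a trigonometric polynomial $d$ with spectrum in $(N,\infty)$ such that*
$$w\ge c\text{ on }F,\qquad\|w\|_1\le\eta,\qquad|d-hw|\le\eta,\qquad S^*d\le C|h|w+\eta.$$

*Proof.* Choose a trigonometric polynomial $q$ with $|q-h|\le\eta'$. Take $g,w$ from Lemma 4 with $\delta=1/\Lambda(\varepsilon)$. The function $v=\tilde g-ig$ has nonnegative spectrum, and
$$|v-w|\le2\varepsilon,\qquad\|v\|_1\le\|v\|_2\le2\varepsilon,\qquad S^*v\le2S^*g.$$
The Fourier coefficients of $qv$ vanish below $-\deg q$ and have modulus at most $2\varepsilon\|q\|_\infty$. Delete those of index at most $N$, and delete a distant tail. This gives $d$ with $\|d-qv\|_A\le C_{q,N}\varepsilon$. Using (2), we obtain
$$|d-hw|\le\eta'+C_{q,N}\varepsilon,\qquad S^*d\le C(|h|+\eta')w+C_{q,N}\varepsilon.$$
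Also $\|w\|_1\le4\varepsilon$. Choose first $\eta'$ and then $\varepsilon$ small. Neither choice depends on $F$. ∎

## 4. Proof of Theorem 2

Let $G=\bigcap O_k$ be null, with $O_k$ open and decreasing. The function $\Phi=\sum1_{O_k}$ is lower semicontinuous and is infinite exactly on $G$. Choose continuous $\Phi_n\ge0$ increasing to $\Phi$. Choose closed arcs $I_l$ with $\sum|I_l|<\infty$ that cover each point of $G$ infinitely often.

**The construction.** We run two interleaved recursions, one for odd $n$ and one for even $n$. (A similar splitting occurs in Bartoszyński's decomposition of a null set into two small sets.) They produce continuous functions $s_n$, which become unbounded only on $G$, and $y_n$, which follow $\cos(s_n/4)$.

Start with $s_1=s_2=0$, $y_1=y_2=1$ and $l_0=0$. There are two kinds of step.

*Step $A_n$.* Put
$$\chi_n=\min\{1,(\Phi_n-s_n)_+\},\qquad h_n=\chi_n\big(\cos(s_n/4)-y_n\big).$$
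Let $\delta_n$ be given by Lemma 5 for $h_n$, for $\eta=2^{-n}$, and for an $N$ exceeding the degrees of all $d_j$ with $j\le n-2$. Choose $l_n>l_{n-1}$ with $\sum_{l\ge l_n}|I_l|<\delta_n$.

*Step $B_n$.* Apply that instance of Lemma 5 to $F_n=\bigcup_{l_n\le l<l_{n+1}}I_l$, obtaining $w_n$ and $d_n$. Put
$$\beta_n=\chi_nw_n,\qquad s_{n+2}=s_n+\beta_n,$$
$$y_{n+2}=y_n+h_nw_n=(1-\beta_n)y_n+\beta_n\cos(s_n/4).$$

We perform the steps in the order $A_1,A_2,B_1,A_3,B_2,A_4,\dots$. Each step then uses only objects already defined.

**Its properties.** If $x\notin G$, then $s_n(x)\le\Phi(x)+1$ for all $n$. If $x\in G$, then $x\in F_n$ for infinitely many $n$ of some parity, and $s_n(x)\to\infty$ along that parity. Otherwise $\chi_n(x)=1$ eventually along it, so $\beta_n(x)\ge c$ infinitely often, a contradiction.

By convexity $|y_n|\le1$. Hence
$$S^*d_n\le C\beta_n+2^{-n},\qquad|d_n-(y_{n+2}-y_n)|\le2^{-n}.\tag{6}$$
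The error $r_n=|y_n-\cos(s_n/4)|$ satisfies $r_{n+2}\le(1-\beta_n)r_n+\beta_n/4$. So $r_n\le1/4$ for all $n$.

Consider either of the power series $\sum_{n\text{ odd}}d_n$ and $\sum_{n\text{ even}}d_n$. Its blocks have successive disjoint spectra. By (6), its partial sums are bounded by an absolute constant $C_1$. At a point $x$ there are two cases along the corresponding parity.

- If $s_n(x)$ is bounded, then $\sum S^*d_n(x)<\infty$, and the series converges.
- If $s_n(x)\to\infty$, then $s_n(x)/4$ comes within $1/4$ of every positive multiple of $\pi$. Thus $y_n(x)\ge1/2$ and $y_n(x)\le-1/2$ both occur infinitely often. By (6), the real parts of the partial sums have oscillation $\limsup-\liminf$ at least $1$.

Both series converge off $G$, and at each point of $G$ at least one diverges.

**Proof of (i).** Write $D$ as a countable union of null $G_\delta$ sets, and list all the resulting series as $f_1,f_2,\dots$. Choose $0<\theta<1$ with $2C_1\theta/(1-\theta)<1$, and put $f=\sum\theta^jf_j$. Its partial sums are uniformly bounded, so $f\in H^\infty$. They converge off $D$ by dominated convergence.

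For $x\in D$, let $j$ be the least index for which $f_j$ diverges at $x$. The oscillation of $\operatorname{Re}S_nf(x)$ is at least $\theta^j-2C_1\sum_{k>j}\theta^k>0$.

**Proof of (ii).** Run the construction with $h_n=\chi_n$, omitting $y_n$. Now $|d_n-\beta_n|\le2^{-n}$ and $S^*d_n\le C\beta_n+2^{-n}$. Since $\|d_n\|_1\le2^{1-n}$ and $\|d_n\|_\infty\le2$, both series belong to every $H^p$ with $p<\infty$. Both converge off $G$. The real parts of their partial sums are bounded below, and at each point of $G$ they tend to $+\infty$ for at least one of the two series. Take the sum of the two series. ∎

## 5. Theorem 1: sufficiency

The next lemma adapts the Kolmogorov–Marcinkiewicz idea of aligning phases to a prescribed support.

**Lemma 6.** *Let $\Omega$ be open, let $F$ be a compact set disjoint from $\Omega$, and suppose $\Pi_\Omega=\infty$ on $F$. For every $\varepsilon>0$ there are finitely many smooth functions $P_j$, supported in $\Omega\cap\{\operatorname{dist}(\cdot,F)<\varepsilon\}$, such that*
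$$\sum_j\|P_j\|_1<\varepsilon,\qquad S^*P_j\le C\text{ on }\mathbb T\setminus\Omega,\qquad\max_jS^*P_j\ge c\text{ on }F.$$

*Proof.* Assume $F\neq\emptyset$. For small $r<\varepsilon$, the set $\Omega'=\Omega\cap\{\operatorname{dist}(\cdot,F)<r\}$ has measure less than $\varepsilon/4$, and still $\Pi_{\Omega'}=\infty$ on $F$. By monotone convergence and compactness, there is an open $W$ with $\overline W\subset\Omega'$ and $\Pi_W\ge1$ on $F$. Since $\Pi_W$ is continuous on $F$, finitely many nonempty compact sets
$$F_j=\{x\in F:2^j\le\Pi_W(x)\le2^{j+1}\},\qquad j\ge0,$$
cover $F$. Fix one of them.

Let $I$ run over the finitely many Whitney arcs of $F_j$ that meet $W$. Take $g_I$ from Lemma 2 for $W\cap\operatorname{int}I$. For $x\in F_j$, as $t$ runs over $I$, the argument of $1/(1-e(x-t))$ varies by at most $\pi/4$, and its modulus varies by a bounded factor. Thus $|R_0g_I(x)|\ge c\,\Pi_{W\cap I}(x)$, and
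$$\sum_I|R_0g_I(x)|\ge c2^j\qquad(x\in F_j).\tag{7}$$

Now let $y\in\mathbb T$, and let $x$ be a nearest point of $F_j$. If $y\notin3I$ and $t\in I$, then $|x-t|\le2|y-t|+6|I|\le8|y-t|$. Use (2) for these arcs, and use $S^*g_I\le C_0$ for the boundedly many others. This gives
$$\sum_IS^*g_I(y)\le8\Pi_W(x)+C\le C2^j\qquad(y\in\mathbb T).\tag{8}$$

List all families $(\sigma_I)$ with values in $\{\pm1,\pm i\}$ as $\sigma^1,\dots,\sigma^q$. Form the Riesz products
$$\rho_I(x)=\prod_{l=1}^q\big(1+\operatorname{Re}(\sigma_I^le(3^lx))\big).$$
They are nonnegative, have integral $1$, and satisfy $\hat\rho_I(3^l)=\sigma_I^l/2$. For a large integer $N$ put
$$P_j(x)=2^{-j}\sum_Ig_I(x)\rho_I(Nx)=\sum_ke(kNx)G_k(x),$$
where $G_k=2^{-j}\sum_I\hat\rho_I(k)g_I$.

The finitely many nonzero $G_k$ do not depend on $N$ and vanish off $\Omega$. By (8), $S^*G_k\le C$ everywhere. For $x\in F_j$, some $l$ satisfies
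$$\operatorname{Re}(\sigma_I^lR_0g_I(x))\ge|R_0g_I(x)|/\sqrt2\quad\text{for every }I.$$
By (3) and (7), $S^*G_{3^l}(x)\ge c$.

Truncating each $G_k$ to frequencies of modulus less than $N/2$ changes it by $o(1)$ in $\|\cdot\|_A$, and places the shifted spectra in disjoint intervals. Hence, uniformly as $N\to\infty$,
$$\max_kS^*G_k-o(1)\le S^*P_j\le\sum_k|G_k|+2\max_kS^*G_k+o(1).$$
Also $\|P_j\|_1\to2^{-j}\sum_I\int g_I\le2^{-j}|W|$. Taking $N$ large for each $j$ proves the lemma. ∎

**Proof of (e)⇒(d).** Put $G=\bigcap\Omega_m$. We build two countable families of smooth functions.

*The first family treats $G$*, as in Zeller's theorem. For every $\eta>0$ there is a trigonometric polynomial $q$ with $\|q\|_1\le\eta$ and $S^*q\ge2$ everywhere. Indeed, scale Kolmogorov's function to have norm $\eta$. By compactness, the maximum modulus of finitely many of its partial sums exceeds $3$ everywhere. A Fejér mean of high order then serves as $q$.

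For each $m$, choose smooth functions $0\le\phi_{m,l}\le1$, with compact supports forming a locally finite family in $\Omega_m$, so that the sets $\{\phi_{m,l}=1\}$ cover $\Omega_m$. Put $Q_{m,l}=\phi_{m,l}q_{m,l}$, with $q_{m,l}$ as above and of sufficiently small norm. By (2), we can ensure that $\|Q_{m,l}\|_1\le2^{-m-l}$ and
$$S^*Q_{m,l}\ge1\text{ where }\phi_{m,l}=1,\qquad S^*Q_{m,l}\le2^{-m-l}\text{ where }\phi_{m,l}=0.$$
At a point of $G$, infinitely many of these maximal functions are at least $1$. At any other point they tend to zero, and only finitely many $Q_{m,l}$ are nonzero.

*The second family treats almost all of $D\setminus G$.* By (e) and inner regularity, there are integers $m_j\ge j$ and compact sets $F_j\subset D\setminus\Omega_{m_j}$ that cover almost all of $D\setminus G$ and on which every $\Pi_{\Omega_m}$ is infinite. For each $j$ and each $m\ge m_j$, apply Lemma 6 to $\Omega_m$, $F_j$ and $\varepsilon=2^{-m}$. Multiply the resulting functions by $2^{-j}$. Their $L^1$ norms have a finite total sum.

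At a point of $F_j$, infinitely many of these functions have $S^*P\ge c2^{-j}$. Now let $x\notin G\cup\bigcup F_j$. Then $x\notin\Omega_m$ for all but finitely many of the pairs $(j,m)$. For all those pairs, $P(x)=0$ and $S^*P(x)\le C2^{-j}$. For fixed $j$, the supports approach $F_j$ and the $L^1$ norms tend to zero as $m\to\infty$, so (2) gives $S^*P(x)\to0$. Hence $S^*P(x)\to0$ along the whole family.

Lemma 1, applied to both families together, gives $f_1\in H^1$ with
$$D(f_1)=D(\operatorname{Re}f_1)=E:=G\cup\bigcup_jF_j\subset D.$$
The set $D\setminus E$ is null. It is the intersection of a $G_{\delta\sigma}$, an $F_\sigma$ and a $G_\delta$, so it is a $G_{\delta\sigma}$. Theorem 2 gives $f_2\in H^\infty$ with $D(f_2)=D(\operatorname{Re}f_2)=D\setminus E$. The two divergence sets are disjoint, so $f_1+f_2$ satisfies (d). ∎

## 6. Theorem 1: necessity

Clearly (d) implies (b) and (c), and each of these implies (a). It remains to prove (a)⇒(e).

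Call an integer interval $J$ *short* if $J$ or $-J$ lies in $[n,2n]$ for some integer $n\ge1$. Put
$$S^\sharp T=\sup_{J\text{ short}}|S_JT|.$$
The next lemma uses Kuttner's device for conjugate series; see [Zy, Ch. XIII].

**Lemma 7.** *Suppose $\sup_N|S_NT|\le1$ on a closed set $K$. Let $x\in K$, $n\ge1$ and $r=1/(8n)$, and suppose $|B(x,r)\setminus K|\le r/4$. Then $|S_JT(x)|\le C$ whenever $J$ or $-J$ lies in $[n,2n]$.*

*Proof.* Translate so that $x=0$. There is $h\in(r/2,r)$ with $\pm h\in K$. The sums of $c_k+c_{-k}$ over intervals of positive integers are bounded by $2$. So are the sums of $(c_k-c_{-k})\sin2\pi kh$, as one sees from $S_NT(h)-S_NT(-h)$.

For $k\in[n,2n]$ we have $\pi/8<2\pi kh<\pi/2$, so $1/\sin2\pi kh$ is bounded and monotone. Summation by parts bounds the sums of $c_k-c_{-k}$ over subintervals of $[n,2n]$. Adding and subtracting finishes the proof. ∎

The following localization of Carleson's theorem is the source of the Dini condition. Its final step resembles Marcinkiewicz's convergence test.

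**Proposition 8.** *Suppose $c_k\to0$ as $|k|\to\infty$, and the partial sums $S_nT$ are uniformly bounded on a closed set $K$. Then $T$ converges at almost every $x$ for which $\Pi_{\mathbb T\setminus K}(x)<\infty$.*

*Proof.* **Step 1: reduction to uniform density points.** Put $\Omega=\mathbb T\setminus K$, and define the closed sets
$$K_\rho=\{y\in K:|\Omega\cap B(y,r)|\le r/4\text{ for }0<r\le\rho\}.$$
Suppose $\Pi_\Omega(x)<\infty$. Then $|\Omega\cap B(x,r)|=o(r)$. Choose a rational $\rho>0$ with $|\Omega\cap B(x,r)|\le r/8$ for $r\le2\rho$.

If $y\in B(x,s)\setminus K_\rho$, then $|\Omega\cap B(y,r)|>r/4$ for some $r\le\rho$. We must have $r<s$, since otherwise $B(y,r)\subset B(x,2r)$. Hence $M1_{\Omega\cap B(x,2s)}(y)>1/8$. The weak type inequality for $M$ gives
$$|B(x,s)\setminus K_\rho|\le C|\Omega\cap B(x,2s)|.$$
Since $\Pi_E(x)=\int_0^\infty|E\cap B(x,s)|s^{-2}ds$, it follows that $\Pi_{\mathbb T\setminus K_\rho}(x)<\infty$.

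It therefore suffices to fix a nonempty $L=K_\rho$ and prove convergence at almost every $x$ with $\Pi_{\mathbb T\setminus L}(x)<\infty$. For the rest of this proof, constants may depend on $T$, $K$ and $\rho$. Lemma 7, together with the trivial bound for $n<1/(8\rho)$, gives $S^\sharp T\le C$ on $L$.

**Step 2: testing near $L$.** Regard $T$ as a distribution. An *$r$-bump at $y$* is a smooth $\psi$ supported in $B(y,r)$ with $|\psi^{(j)}|\le r^{-j}$ for $j=0,1,2$. We claim that every $r$-bump at a point of $L$ satisfies
$$|\langle T,\psi\,e(n\,\cdot)\rangle|\le Cr\qquad(n\in\mathbb Z).\tag{9}$$

For $r\ge1/2$ this follows from $\|\psi\|_A\le C$. Otherwise translate the point to $0$. The pairing equals $\sum c_km(k)$, where $m(\xi)=\int_{-r}^r\psi(t)e((n+\xi)t)\,dt$. Integration by parts gives
$$|m(\xi)|+r^{-1}|m'(\xi)|\le Cr(1+r|n+\xi|)^{-2}.$$
In particular $\sup|m|+\int|m'|\le Cr$.

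Split $m$ into its even part $m_e$ and its odd part $m_o$. The symmetric partial sums at $0$ are bounded, so summation by parts gives $|\sum c_km_e(k)|\le Cr$. For the odd part, sum by parts on each block $\pm[2^l,2^{l+1})$ and use $S^\sharp T(0)\le C$. This yields
$$\Big|\sum c_km_o(k)\Big|\le C\int_0^\infty\Big(|m_o'(\xi)|+\frac{|m_o(\xi)|}{\xi}\Big)d\xi\le Cr.$$
The last bound uses $|m_o(\xi)|\le Cr^2\xi$ for $\xi\le1/r$, and $\int|m|\le C$ for the remaining range. This proves (9).

**Step 3: removing the gaps.** Take a smooth partition of unity $(\phi_I)$ on $\mathbb T\setminus L$, indexed by the Whitney arcs of $L$, with $\operatorname{supp}\phi_I\subset2I$ and $|\phi_I^{(j)}|\le C|I|^{-j}$ for $j\le2$. Each $\phi_I$ is a bounded multiple of an $8|I|$-bump at a point of $L$. By (9), the Fourier coefficients of $T_I=\phi_IT$ are bounded by $C|I|$. We may therefore define
$$T_0=T-\sum_IT_I.$$

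We claim that $T_0\in L^\infty$. Let $\psi$ be an $r$-bump at an arbitrary point $y$, and put $\Psi=\psi\,(1-\sum_{|I|>r}\phi_I)$. Then
$$\langle T_0,\psi\rangle=\langle T,\Psi\rangle-\sum_{|I|\le r}\langle T,\phi_I\psi\rangle.$$
If $\Psi(t)\ne0$, then $\operatorname{dist}(t,L)\le7r$. So $\Psi$ is a bounded multiple of a $10r$-bump at a point of $L$, and the first term is $O(r)$. By (9), each term of the sum is $O(|I|)$, and it vanishes unless $I\subset B(y,3r)$. Thus $|\langle T_0,\psi\rangle|\le Cr$. The mollifications of $T_0$ are therefore uniformly bounded, which proves the claim.

**Step 4: equiconvergence.** Suppose $\Pi_{\mathbb T\setminus L}(x)<\infty$; in particular $x\in L$. With $\psi_I(t)=\phi_I(t)/(1-e(x-t))$, we have
$$S_nT_I(x)=\big\langle T,\ \psi_I(t)\,[e(-n(x-t))-e((n+1)(x-t))]\big\rangle.$$
This tends to zero as $n\to\infty$, because $c_k\to0$ and $\psi_I$ is smooth. By (9),
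$$|S_nT_I(x)|\le\frac{C|I|}{\operatorname{dist}(x,I)}\le C\,\Pi_I(x).$$
These bounds are summable over $I$, so $S_nT(x)-S_nT_0(x)\to0$. Carleson's theorem for $T_0$ completes the proof. ∎

**Proof of (a)⇒(e).** If $c_k\to0$, take $\Omega_m=\{\sup_n|S_nT|>m\}$ and apply Proposition 8.

Otherwise there are $n_j\to\infty$ for which $\rho_j=(|c_{n_j}|^2+|c_{-n_j}|^2)^{1/2}$ is bounded away from zero. Put $A_j(x)=c_{n_j}e(n_jx)+c_{-n_j}e(-n_jx)$. The increasing closed sets
$$K_m=\{x:|A_j(x)|\le\rho_j/2\text{ for all }j\ge m\}$$
cover the set of convergence. By the Riemann–Lebesgue lemma, $\int_{K_m}|A_j|^2/\rho_j^2\to|K_m|$. Hence $|K_m|\le|K_m|/4$, so $K_m$ is null. Take $\Omega_m=\mathbb T\setminus K_m$. This completes the proof of Theorem 1. ∎

**Proof of the Corollary.** Constants here may depend on $(\alpha_n)$. The gaps created at step $n$ have length comparable to $2^{-n}\alpha_n$. Hence, for $x\in K$,
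$$|B(x,2^{-n})\setminus K|\ge c2^{-n}\sum_{l>n}\alpha_l.$$
If $\sum n\alpha_n=\infty$, it follows that $\Pi_{\mathbb T\setminus K}=\infty$ everywhere. Then (e) holds for $D=\mathbb T\setminus E$ with $\Omega_m=\mathbb T\setminus K$.

If $\sum n\alpha_n<\infty$, then
$$\int_K\Pi_{\mathbb T\setminus K}\le C\sum_{\text{gaps }I}|I|\log\frac2{|I|}\le C+C\sum_n\alpha_n\Big(n+\log\frac1{\alpha_n}\Big)<\infty,$$
because $\alpha\log(1/\alpha)\le n\alpha+e^{-n}$. Suppose (e) holds. The closed sets $\mathbb T\setminus\Omega_m$ cover $E$, so by Baire's theorem one of them contains a nonempty relatively open part of $K$. That part has positive measure. Almost all of its points lie in $D$ and satisfy $\Pi_{\Omega_m}<\infty$, a contradiction. ∎

## 7. Continuous functions

**Lemma 9.** *For $f\in L^\infty$, an arc $I$, a point $y\in\bar I$ and $\eta>0$,*
$$|\{x\in I:S^\sharp f(x)>2S^\sharp f(y)+\eta\}|\le C\eta^{-2}\|f\|_\infty^2|I|.$$

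*Proof.* Normalize $\|f\|_\infty=1$. By (1) and Chebyshev's inequality, it suffices to prove
$$|S_Jf(x)|\le2S^\sharp f(y)+S^*(f1_{3I})(x)+C\tag{10}$$
for $x\in I$ and $J=\{a,\dots,b-1\}\subset\pm[n,2n]$. This is trivial if $n<8$ or $|I|\ge1/3$.

Otherwise let $I'$ be concentric with $I$ and of length $r=\max(|I|,1/n)$. Put $g=f1_{\mathbb T\setminus3I'}$. The kernel of $S_J$ is bounded by $n+1$, so $3I'\setminus3I$ contributes $O(1)$. By (4),
$$|S_Jf(x)|\le S^*(f1_{3I})(x)+|R_ag(y)|+|R_bg(y)|+C.$$

Put $L=\max(1,\lfloor1/(4r)\rfloor)\le n/4$, and consider the normalized Fejér kernel
$$\Gamma(u)=\Big(\frac{\sin\pi Lu}{L\sin\pi u}\Big)^2=\sum_{|l|<L}\gamma_le(lu),\qquad\gamma_l\ge0,\quad\sum\gamma_l=1.$$
We have $\Gamma(u)\le Cr^2/|u|^2$ and $0\le1-\Gamma(u)\le C|u|^2/r^2$. For $p\in\{a,b\}$ these bounds give $e(py)R_pg(y)=(f*k_p)(y)+O(1)$, where
$$k_p(u)=e(pu)\frac{1-\Gamma(u)}{1-e(u)}=\sum_l\gamma_l\frac{e(pu)-e((p+l)u)}{1-e(u)}.$$
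Since $|p|\ge n-1\ge3L$, each nonzero fraction in the sum is, up to sign, the kernel of a short interval. Thus $|(f*k_p)(y)|\le S^\sharp f(y)$, which proves (10). ∎

Let $f\in C(\mathbb T)$. The de la Vallée Poussin means $V_n=\frac1n\sum_{l=n}^{2n-1}S_l$ have norm at most $3$ on $C(\mathbb T)$, and $V_nf\to f$ uniformly. Choose $n_{j+1}\ge2n_j$ so that $P_j=V_{n_{j+1}}f-V_{n_j}f$ satisfies $\|P_j\|_\infty\le4^{-j}$. Define the continuous functions
$$u_j=\max_n|S_nP_j|,\qquad U_j=S^\sharp P_j.$$

If the series of $f$ converges at $x$, summation by parts gives $u_j(x)\to0$. Conversely, for $j\ge2$ and $n_j\le n<n_{j+1}$, the spectra of the $P_j$ show that
$$|S_nf-f|\le u_{j-1}+u_j+C4^{-j}.\tag{11}$$
Hence $D(f)=\{x:u_j(x)\not\to0\}$. Since $|S_nP_j-V_nP_j|\le2U_j$, we also have
$$u_j\le2U_j+3\cdot4^{-j}.\tag{12}$$

### Proof of Theorem 3

*Necessity.* For $f$ in the disc algebra we have $U_j\le2u_j$. Therefore
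$$D(f)=\{x:U_j(x)\not\to0\}=\bigcup_k\limsup_jF_{j,k},\qquad F_{j,k}=\overline{\{U_j>1/k\}}.$$
Each $F_{j,k}$ is a finite union of nondegenerate closed arcs, because $U_j^2$ is a maximum of finitely many trigonometric polynomials. If $y\notin D(f)$, Lemma 9 with $\eta=1/(2k)$ gives
$$M1_{F_{j,k}}(y)\le Ck^216^{-j}\le2^{-j}$$
for all large $j$. The set $D(f)$ is null by Carleson's theorem.

*Sufficiency.* Let $D=\bigcup_k\limsup_jF_{j,k}$ be as in the theorem. Put $\Lambda_n=\Lambda(2^{-n})$ from Lemma 4. Choose increasing integers $j_n$ with $\tau_n:=2^{1-j_n}\le1/(20\Lambda_n)$.

Fix $k$, and set
$$E_n=\bigcup_{j_n\le j<j_{n+1}}F_{j,k},\qquad L_n=\{M1_{E_n}\le\tau_n\}.$$
The set $L_n$ is closed and disjoint from $E_n$. Each $y\notin D$ belongs to $L_n$ for all large $n$. Discard the finitely many $n$ for which $L_n$ is empty.

Only finitely many Whitney arcs $I$ of $L_n$ meet $E_n$, and each satisfies $|E_n\cap\bar I|\le6\tau_n|I|$. Apply Lemma 4 to $E_n\cap\bar I$, with $\varepsilon=2^{-n}$ and $\delta=|I|/(2\Lambda_n)$. The resulting $g$ is supported in $\overline{2I}$. Put $Q_{k,n,I}=2^{-k}g$. Everywhere,
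$$\sum_I|Q_{k,n,I}|\le C2^{-k-n},\qquad S^*Q_{k,n,I}\le C2^{-k}.$$
Moreover $S^*Q_{k,n,I}\ge c2^{-k}$ on $E_n\cap I$, while (2) gives $S^*Q_{k,n,I}\le C2^{-k-n}$ on $L_n$.

Enumerate all these functions. The sum of their moduli converges uniformly, and their maximal partial sums fail to tend to zero exactly on $D$. Lemma 1 gives the required $f$.

*The last assertion.* A $G_{\delta\sigma}$ subset of a null $F_\sigma$ is a countable union of $G_\delta$ sets $G$, each contained in a compact null set $K$. Write $G$ as a decreasing intersection of relatively open subsets of $K$. Since $K$ is totally disconnected, each of these is a countable disjoint union of relatively clopen sets. Listing all the pieces as $L_j$, with repetitions, gives $G=\limsup L_j$.

Choose $0<\rho_j\le1/j$ so that the $\rho_j$-neighbourhood $B_j$ of $L_j$ meets $K$ only in $L_j$. Then $\limsup B_j=G$. Cover $L_j$ by a finite union $F_j$ of nondegenerate closed arcs, each meeting $L_j$, of total length at most $2^{-j-1}\rho_j$. Then $L_j\subset F_j\subset B_j$ and $M1_{F_j}\le2^{-j}$ off $B_j$, as required. ∎

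### Proof of Theorem 4

Since $D(f)$ is of second category, there are $\alpha>0$ and an open arc $I_0$ in which $\{\limsup u_j>\alpha\}$ is dense. Call $x$ *good* if $U_j(x)\to0$. By (1), almost every point is good.

**Step 1.** *There is an absolute $C_2$ with the following property. Let $x\in I_0$ be good and $0<\eta<\alpha$. For every sufficiently large $m$, each neighbourhood of $x$ contains a good point $z$ with*
$$\eta<\sup_{j\ge m}u_j(z)<C_2\eta.$$

Apply Lemma 9 to $P_j$ with $\eta/8$, use (12), and sum over $j\ge m$. For large $m$, every arc $I$ and every $y\in\bar I$ then satisfy
$$|\{z\in I:u_j(z)>4U_j(y)+\eta/2\text{ for some }j\ge m\}|\le|I|/32.\tag{13}$$
We may also assume $U_j(x)\le\eta/8$ for $j\ge m$. The open set $O=\{\sup_{j\ge m}u_j>\eta\}$ is dense in $I_0$, and (13) gives $M1_O(x)\le1/32$.

Take $x'\in O$ close to $x$, and let $I$ be the component of $\{M1_O>1/8\}$ containing $x'$. It is a union of open arcs in which $O$ has density greater than $1/8$. Covering its compact subsets by such arcs with overlap at most two gives $|O\cap I|\ge|I|/16$. The bound on $M1_O(x)$ now yields
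$$|I|/16\le(|I|+|x-x'|)/32.$$
Thus $|I|\le|x-x'|$, so $I$ lies as close to $x$ as we wish.

An endpoint $y$ of $I$ satisfies $M1_O(y)\le1/8$, and in particular $y\notin O$. Lemma 7, applied to $P_j/\eta$ and $K=\mathbb T\setminus O$, gives $U_j(y)\le C\eta$ for all $j\ge m$. By (13), we have $\sup_{j\ge m}u_j<C_2\eta$ on a subset of $O\cap I$ of positive measure. Choose a good point $z$ in that subset.

**Step 2.** *Let $x,\eta,m$ be as in Step 1, and let $N\subset I_0$ be an open neighbourhood of $x$. There are good points $z_l$ converging to a point $z\in N$ such that*
$$\sup_{j\ge m}u_j(z_l)<C_2\eta\quad\text{for all }l,\qquad\eta\le\limsup_ju_j(z)\le C_2\eta.$$

Put $m_1=m$ and $N_0=N$, and take $z_1\in N$ from Step 1. Given $z_l$ and $m_l$, choose $m_{l+1}>m_l$ large enough for Step 1 at $z_l$, and so large that
$$\eta<\max_{m_l\le j<m_{l+1}}u_j<C_2\eta$$
holds at $z_l$. By continuity, this holds on a closed arc $N_l\subset N_{l-1}$ centred at $z_l$, of length less than $1/l$. Apply Step 1 at $z_l$, with $m_{l+1}$, to obtain $z_{l+1}$ in the interior of $N_l$. The limit $z$ lies in every $N_l$, and both assertions follow.

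The point $z$ belongs to $D(f)$. By (11), the partial sums at $z$ are bounded. This proves the second assertion of the theorem.

**Step 3.** Suppose $D(f)=\bigcap O_k$ with $O_k$ open. Put $\eta_k=2^{-k}\alpha$. Start with $N_0=I_0$, a good point $x_0\in I_0$, and an integer $m_1$ large enough for Step 1 at $(x_0,\eta_1)$.

Suppose $x_{k-1}$ is a good interior point of $N_{k-1}$, and $m_k$ is large enough for $(x_{k-1},\eta_k)$. The limit point in Step 2 belongs to $O_k$. So one of the approximating points is a good point $x_k\in O_k\cap\operatorname{int}N_{k-1}$ with
$$\sup_{j\ge m_k}u_j(x_k)<C_2\eta_k.$$
Choose $m_{k+1}>m_k$ large enough for $(x_k,\eta_{k+1})$. Then choose a closed arc $N_k\subset O_k\cap N_{k-1}$, centred at $x_k$, on which $u_j<C_2\eta_k$ for $m_k\le j<m_{k+1}$.

A point of $\bigcap N_k$ belongs to $\bigcap O_k=D(f)$. But $u_j\to0$ at that point, so the series converges there. This contradiction completes the proof. ∎
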